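\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[unipotent groups and zero-cycles of degree one]{Unipotent groups and their torsors: zero-cycles of degree one without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{theorem}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{exmpx}[thmx]{Example}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
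\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\begin{abstract}
A question going back to Serre asks whether a torsor under a smooth connected linear algebraic group must have a rational point once it has a zero-cycle of degree one. We show that the answer is no in every characteristic $p>0$.

First, over every local field and every infinite finitely generated field of characteristic $p$, we construct torsors under smooth connected unipotent groups which have points over two separable extensions of coprime degrees, although all of their closed points have degree above a prescribed bound.

Second, we determine where the failure begins. Our groups have nilpotency class $p$, and the answer is yes for unipotent groups of smaller class. Over a function field, points of unipotent torsors always descend along a given separable extension if and only if its Galois closure has degree prime to $p$.

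Third, over every global function field we find such a torsor which also has points over all completions. The question for reductive groups is left open.
\end{abstract}

\maketitle

\tableofcontents
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\section{Introduction}

Let $G$ be a smooth connected linear algebraic group over a field $k$ and let $X$ be a $G$-torsor. If $X$ has a zero-cycle of degree one, must $X$ have a rational point? This is known as Serre's question. It originates in \cite{Serre62, Serre95}; for its formulation over arbitrary fields, and for its history, see \cite{Totaro, Black, GSS}.

When $G$ is commutative, restriction and corestriction give a positive answer. Sansuc \cite{Sansuc} obtained a positive answer over number fields. Over general fields of characteristic different from $2$, the theorem of Bayer-Fluckiger and Lenstra \cite{BL} on hermitian forms settles many classical groups. Building on it, Black \cite{Black} treated simply connected and adjoint groups of classical type, and Bhaskhar \cite{Bhaskhar} treated reductive groups with factors of types $A$, $B$, and $C$. Two natural strengthenings of the question are false. Florence \cite{Florence} and Parimala \cite{Parimala} showed that torsors cannot be replaced by homogeneous spaces. Gordon-Sarney and Suresh \cite{GSS}, answering a question of Totaro, found torsors with a zero-cycle of degree $d>1$ and no closed point of degree dividing $d$. As far as we know, no counterexample to Serre's question itself has been given, for any connected group over any field.

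Over a perfect field the unipotent radical has no effect on the question, and so the work above concentrates on reductive groups. Over an imperfect field a smooth connected unipotent group can have nontrivial torsors. Since such a group is an iterated central extension of commutative groups, one might expect the commutative case to propagate. Our first result shows that it does not.

\begin{thmx}[Theorem \ref{thm:main}]
Let $k$ be a local field, or an infinite finitely generated field, of characteristic $p>0$, and let $N\geq 1$. Then there are a smooth connected unipotent $k$-group $G$ and a $G$-torsor $X$ such that:
\begin{enumerate}
\item $X$ has points over two finite separable extensions of $k$ of coprime degrees;
\item $X$ has no closed point of degree at most $N$. In particular, $X(k)=\emptyset$.
\end{enumerate}
\end{thmx}

Serre's question therefore has a negative answer for smooth connected linear algebraic groups. We stress that we prove nothing about reductive groups. For these, and hence for all groups over perfect fields, the question remains open.

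The torsors are explicit. The smallest one takes a few lines to write down.

\begin{exmpx}[Example \ref{exmp:two}]
Let $k$ be $\F_2(s)$ or $\F_2((s))$, let $E=k(s^{1/3})$, and let $L$ be the Galois closure of $E/k$. For $m=1,2$, let $R_m$ be the $k$-group of polynomials $c_0+c_1T+\cdots+c_mT^m$ such that
\[c_0=c_0^8+sc_1^8+\cdots+s^mc_m^8.\]
Let $X$ be the variety of pairs $(a,b)\in \Res_{E/k}(R_1)\times \Res_{L/k}(R_2)$ satisfying
\[\Tr_{E/k}(a)=1\quad\mbox{and}\quad \Tr_{L/E}(b)=a'a'',\]
where $a'$ and $a''$ are the two other conjugates of $a$. Then $X$ is a torsor under a smooth connected unipotent group of dimension $8$. It has points of degrees $2$ and $3$, and no rational point.
\end{exmpx}

Such an example needs both a sufficiently noncommutative group and a field extension that is not Galois. We find the exact threshold in each case. Here a \textit{function field} is a finitely generated transcendental extension of an arbitrary field.

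\begin{thmx}[Proposition \ref{prop:class} and Theorem \ref{thm:criterion}]
Let $k$ be a field of characteristic $p>0$.
\begin{enumerate}
\item Serre's question has a positive answer for unipotent $k$-groups of nilpotency class less than $p$. The groups of Theorem A have class exactly $p$.
\item Suppose that $k$ is a function field and that $E/k$ is finite and separable. Then $X(E)\neq\emptyset$ implies $X(k)\neq\emptyset$, for all torsors $X$ under smooth connected unipotent $k$-groups, if and only if the Galois closure of $E/k$ has degree prime to $p$.
\end{enumerate}
\end{thmx}

In Theorem A the rational points are obstructed by a single valuation. This is not an essential feature.

\begin{thmx}[Theorem \ref{thm:hasse}]
Over every global function field $k$ there is a torsor under a smooth connected unipotent group which has a zero-cycle of degree one and a point over every completion of $k$, but no $k$-point.
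\end{thmx}

Over number fields, Sansuc \cite{Sansuc} explains all failures of the Hasse principle for torsors under connected linear groups by locally constant Brauer classes. Theorem D shows that this statement does not carry over to global function fields either; see Remark \ref{rmk:BM}.

The mechanism behind these results is a count. Suppose that a group $\Gamma$ permutes a finite set $I$ transitively. Try to attach a scalar $c_w$ of characteristic $p$ to each word $w$ in the letters of $I$, in a $\Gamma$-invariant way, so that $\sum_i c_i=1$ and so that the sum of the $c_w$ over all orderings of a subset $S$ is $\prod_{i\in S}c_i$. A stabilizer of a letter has no trouble fixing a solution. But if an element of $\Gamma$ permutes $p$ letters cyclically, then the sum over their orderings vanishes while the product does not. In a Galois twist, the coefficients are normally conjugated along with the letters, and the contradiction disappears. We restore it by taking coefficients in a graded ring of forms of vector groups which have very few points.

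Several ingredients have precedents. For finite groups the analogous failure is known: Losey and Stonehewer \cite{LS} give complements to the quaternion group in $Q_8\rtimes S_3$ that are locally conjugate but not conjugate. Forms of vector groups defined by $p$-polynomials were studied by Russell \cite{Russell} and Tits (see \cite[Appendix B]{CGP}), and the scarcity of their rational points by Oesterl\'e \cite{Oesterle}. Rosengarten \cite{Rosengarten} has used noncommutative wound groups, based on an example of Gabber, to produce other arithmetic pathologies. The algebra of words without repeated letters is the one Milnor used for link groups \cite{Milnor}.

\subsection*{Outline}
Section \ref{sec:positive} contains the two positive results, on Galois extensions of degree prime to $p$ and on groups of small class. In Section \ref{sec:construction} we attach a group and a torsor to any finite separable extension, and we give a criterion for this torsor to have no points. In Section \ref{sec:pointless} we verify the criterion over discretely valued fields and over function fields, which gives the remaining statements above.

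\subsection*{Notation and Conventions}
\begin{itemize}
\item Throughout, $k$ is a field of characteristic $p>0$, with separable closure $k^s$ and algebraic closure $\overline{k}$.
\item Algebraic groups are affine and of finite type, and they act on their torsors from the right.
\item The \textit{class} of a smooth unipotent group $G$ is the nilpotency class of $G(\overline{k})$.
\item Discrete valuations are normalized to have value group $\mathbb{Z}$.
\end{itemize}

\addtocontents{toc}{\protect\setcounter{tocdepth}{2}}

\section{Descent along extensions of degree prime to \texorpdfstring{$p$}{p}}\label{sec:positive}

In this section $G$ is a smooth unipotent $k$-group and $X$ is a $G$-torsor. Since $G$ embeds in a group of unitriangular matrices, $G(L)$ is a nilpotent group of $p$-power exponent for every field $L\supset k$.

\subsection{Galois extensions}
The following standard fact will supply one of the two points in Theorem A.

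\begin{proposition}\label{prop:galois}
If $L/k$ is a finite Galois extension of degree prime to $p$ and $X(L)\neq\emptyset$, then $X(k)\neq\emptyset$.
\end{proposition}

\begin{proof}
The class of $X$ lies in $\mathrm{H}^1(\Gamma,G(L))$, where $\Gamma=\Gal(L/k)$. The lower central series of $G(L)$ is finite and $\Gamma$-stable. Its successive quotients are abelian groups of $p$-power exponent, so they have trivial $\mathrm{H}^1$. The exact sequences of pointed sets attached to the series show that $\mathrm{H}^1(\Gamma,G(L))$ is trivial.
\end{proof}

\subsection{Groups of small class}
We use the following part of the Lazard correspondence \cite{Lazard}; see also \cite[Chapter 10]{Khukhro}. Every nilpotent group of $p$-power exponent and class less than $p$ carries an abelian group law $+$, such that $x+y=xy$ whenever $x$ and $y$ commute, and such that every homomorphism between two of these groups respects $+$. This lets us take barycenters.

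If a group $P$ acts simply transitively on a set $Y$ and $b,x\in Y$, we write $b\backslash x$ for the element of $P$ that carries $b$ to $x$.

\begin{lemma}\label{lem:barycenter}
Let $P$ be a nilpotent group of $p$-power exponent and class less than $p$, acting simply transitively on $Y$. Let $x_1,\dots,x_m\in Y$ with $p\nmid m$. Then there is a unique $b\in Y$ for which $\sum_i b\backslash x_i$ is the identity of $P$.
\end{lemma}

\begin{proof}
We induct on the class, the case of the trivial group being clear. Let $Z$ be the center of $P$. By induction there is a unique solution $\overline{b}\in Y/Z$ for the images of the $x_i$, and any solution in $Y$ must lift $\overline{b}$. Choose one lift $b$. Then $z=\sum_i b\backslash x_i$ lies in $Z$. For $u\in Z$ we have $(bu)\backslash x_i=u^{-1}+b\backslash x_i$, and so $\sum_i (bu)\backslash x_i=zu^{-m}$. Exactly one $u\in Z$ satisfies $u^m=z$.
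\end{proof}

\begin{proposition}\label{prop:class}
If $G$ has class less than $p$ and $X$ has a zero-cycle of degree prime to $p$, then $X(k)\neq\emptyset$.
\end{proposition}

\begin{proof}
Some closed point of $X$ has degree $m$ prime to $p$. Its residue field is separable over $k$, so it gives a Galois orbit $x_1,\dots,x_m\in X(k^s)$. Apply Lemma \ref{lem:barycenter} with $P=G(k^s)$ and $Y=X(k^s)$. The group $\Gal(k^s/k)$ permutes the $x_i$ and acts on $P$ by automorphisms, which respect $+$. By uniqueness it fixes $b$.
\end{proof}

\begin{remark}\label{rmk:index}
If $G$ is connected, then $X$ has a point over the perfect closure of $k$, since there $G$ is an iterated extension of copies of $\mathbb{G}_a$. So $X$ always has a closed point of $p$-power degree. It follows that $X$ has a zero-cycle of degree one as soon as it has a point over an extension of degree prime to $p$.
\end{remark}

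\section{A torsor attached to a separable extension}\label{sec:construction}

For this whole section we fix an element $s\in k^\times$ and a power $q>1$ of $p$.

\subsection{A graded ring of forms of vector groups}
Let $A$ be a commutative $k$-algebra. The map
\[\Phi:A[T]\rightarrow A,\qquad \sum_i c_iT^i\mapsto \sum_i c_i^qs^i\]
is a ring homomorphism, and so is the map $f\mapsto f(0)$. For $m\geq 1$ we set
\[R_m(A)=\{f\in A[T] : \deg(f)\leq m \mbox{ and } \Phi(f)=f(0)\}.\]
Thus $R_m$ is the subgroup scheme of $\mathbb{G}_a^{m+1}$ with equation
\begin{equation}\label{eq:Rm}
c_0=c_0^q+sc_1^q+\cdots+s^mc_m^q.
\end{equation}

\begin{lemma}\label{lem:ring}
The group $R_m$ becomes isomorphic to $\mathbb{G}_a^m$ over $\overline{k}$. Multiplication of polynomials maps $R_i\times R_j$ into $R_{i+j}$, and the constant polynomial $1$ lies in $R_1(k)$.
\end{lemma}

\begin{proof}
Over $\overline{k}$, replace the coordinate $c_1$ by $u=\sum_i s^{i/q}c_i$. Equation (\ref{eq:Rm}) becomes $c_0=u^q$, so $u,c_2,\dots,c_m$ give an isomorphism with $\mathbb{G}_a^m$. The other claims hold because the locus where two ring homomorphisms agree is a subring.
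\end{proof}

\subsection{The group and its torsor}
Let $I$ be a set with $d$ elements, where $1\leq d<\infty$. By a \textit{word} we mean a sequence $w=(i_1,\dots,i_m)$ of distinct elements of $I$ whose length $|w|=m$ satisfies $1\leq m\leq p$. We identify the words of length one with the elements of $I$. For $S\subset I$ with $1\leq |S|\leq p$, let $\Ord(S)$ be the set of words whose set of letters is $S$.

Start with the free associative $A[T]$-algebra on variables $x_i$, for $i\in I$. Divide by all monomials that have a repeated letter or have length greater than $p$. The quotient is a free $A[T]$-module, with basis given by $1$ and the monomials $x_w=x_{i_1}\cdots x_{i_m}$. By Lemma \ref{lem:ring}, the additive subgroup
\[J(A)=\bigoplus_w R_{|w|}(A)\,x_w\]
is closed under multiplication. Any product of $p+1$ of its elements vanishes. Hence $U(A)=1+J(A)$ is a group under multiplication, and $U$ is an algebraic $k$-group. We write its points as $g=1+\sum_w g_wx_w$.

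\begin{definition}\label{def:H}
Let $H_I\subset U$ be the closed subscheme defined by the equations
\begin{equation}\label{eq:shuffle}
\sum_{w\in \Ord(S)}g_w=\prod_{i\in S}g_i\qquad\mbox{for all } S\subset I \mbox{ with } 2\leq |S|\leq p.
\end{equation}
Define $t:H_I\rightarrow R_1$ by $t(g)=\sum_{i\in I}g_i$, and set $G_I=t^{-1}(0)$ and $X_I=t^{-1}(1)$.
\end{definition}

\begin{lemma}\label{lem:group}
The scheme $H_I$ is a subgroup of $U$ and $t$ is a homomorphism. The group $G_I$ is smooth, connected, and unipotent of class at most $p$, and $X_I$ is a $G_I$-torsor.
\end{lemma}

\begin{proof}
Let $\pi$ be the quotient map to the algebra in which the $x_i$ are made to commute, and put $y_i=\pi(x_i)$. This algebra is free over $A[T]$ on the squarefree monomials of degree at most $p$, and $y_i^2=0$. The equations (\ref{eq:shuffle}) say exactly that
\[\pi(g)=\prod_{i\in I}(1+g_iy_i).\]
Each $g\mapsto g_i$ is a homomorphism $U\rightarrow R_1$, and $(1+ay_i)(1+by_i)=1+(a+b)y_i$. So both sides of the displayed equation are multiplicative in $g$. This proves the first claim.

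For each $S$, equation (\ref{eq:shuffle}) can be solved for one coefficient $g_w$ with $w\in\Ord(S)$, because its right-hand side lies in $R_{|S|}$. The value of $t$ can likewise be prescribed by solving for one $g_i$. As schemes, both $G_I$ and $X_I$ are therefore isomorphic to
\begin{equation}\label{eq:product}
R_1^{\,d-1}\times\prod_{m=2}^{p}R_m^{\binom{d}{m}(m!-1)}.
\end{equation}
By Lemma \ref{lem:ring} this is an affine space over $\overline{k}$. So $G_I$ is smooth and connected, and the nonempty fiber $X_I$ of $t$ is a $G_I$-torsor.

Finally, let $U_m\subset U$ be the subgroup on which $g_w=0$ for all $|w|<m$. Then $U_1=U$, $U_{p+1}=1$, and $[U,U_m]\subset U_{m+1}$, and $U_m/U_{m+1}$ is a power of $R_m$. Thus $U$, and with it $G_I$, is unipotent and nilpotent of class at most $p$.
\end{proof}

The symmetric group of $I$ acts on $U$ by permuting the letters. It acts by group automorphisms and preserves $H_I$ and $t$. Since our schemes are affine, we can twist them by Galois descent.

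\begin{definition}\label{def:twist}
Let $E/k$ be a finite separable extension and take $I=\Hom_k(E,k^s)$. We write $H(E,s,q)$, $G(E,s,q)$, and $X(E,s,q)$ for the twists of $H_I$, $G_I$, and $X_I$ by the action of $\Gal(k^s/k)$ on $I$.
\end{definition}

Thus $G(E,s,q)$ is a smooth connected unipotent $k$-group of class at most $p$, and $X=X(E,s,q)$ is a torsor under it. The points of $X$ are described as follows. Let $K/k$ be any field extension, and let $L$ be a compositum of $K$ with the Galois closure of $E/k$. Then $\Gamma=\Gal(L/K)$ acts faithfully on $I$, hence on words, and
\begin{equation}\label{eq:points}
X(K)=\{g\in X_I(L) : g_{\gamma w}=\gamma(g_w)\mbox{ for all }\gamma\in\Gamma\mbox{ and all words }w\}.
\end{equation}

\begin{proposition}\label{prop:Epoint}
The torsor $X(E,s,q)$ has an $E$-point.
\end{proposition}

\begin{proof}
Choose $i\in I$ and put $g=1+x_i$. The coefficient of $x_i$ is $1\in R_1(k)$ and all other coefficients are zero. Both sides of (\ref{eq:shuffle}) vanish and $t(g)=1$, so $g\in X_I(k)$. For $K=i(E)$ the group $\Gamma$ fixes $i$, and therefore $g$ satisfies the condition in (\ref{eq:points}).
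\end{proof}

\subsection{An obstruction to rational points}
We keep the notation $K$, $L$, and $\Gamma$ of (\ref{eq:points}).

\begin{proposition}\label{prop:obstruction}
Assume that the following two conditions hold.
\begin{enumerate}[label=(O\arabic*)]
\item\label{item:o1} The group $\Gamma$ is transitive on $I$, and its order is divisible by $p$.
\item\label{item:o2} There are a $\Gamma$-stable subring $\mathcal{O}\subset L$ and a ring homomorphism $\rho$ from $\mathcal{O}$ to a field such that
\[f(0)\in\mathcal{O}\quad\mbox{and}\quad\rho(\gamma(f(0)))=\rho(f(0))\]
for all $1\leq m\leq p$, all $f\in R_m(L)$, and all $\gamma\in\Gamma$.
\end{enumerate}
Then $X(E,s,q)$ has no $K$-point.
\end{proposition}

\begin{proof}
Suppose that $g$ is a $K$-point, and set $c_w=\rho(g_w(0))$. By (\ref{eq:points}) and \ref{item:o2} we have $c_{\gamma w}=c_w$ for all $\gamma\in \Gamma$. By transitivity, the $c_i$ for $i\in I$ have a common value $c$. The equation $t(g)=1$ gives $dc=1$, so $c\neq 0$.

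Choose $\sigma\in\Gamma$ of order $p$. As $\Gamma$ acts faithfully on $I$, the group $\langle\sigma\rangle$ has an orbit $S\subset I$ with $p$ elements. Every nontrivial power of $\sigma$ moves every letter of $S$, so $\langle\sigma\rangle$ acts freely on $\Ord(S)$. The function $w\mapsto c_w$ is constant on the orbits and takes values in a field of characteristic $p$. Evaluating (\ref{eq:shuffle}) at $T=0$ and applying $\rho$, we get
\[c^p=\sum_{w\in\Ord(S)}c_w=0,\]
which is a contradiction.
\end{proof}

\section{Torsors without rational points}\label{sec:pointless}

It remains to arrange \ref{item:o2}. In both settings below we use one observation: if $v$ is a discrete valuation and $q\nmid jv(z)$ for $1\leq j\leq p$, then
\begin{equation}\label{eq:min}
v\Big(\sum_{i=0}^{p}z^ib_i^q\Big)=\min_i\big(iv(z)+qv(b_i)\big)
\end{equation}
for all $b_0,\dots,b_p$. Indeed, the valuations of the nonzero terms are distinct modulo $q$.

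\subsection{Discretely valued fields}

\begin{lemma}\label{lem:valued}
Let $L\supset k$ be a field with a discrete valuation $v$ such that $q\nmid jv(s)$ for $1\leq j\leq p$. If $m\leq p$ and $f\in R_m(L)$, then $v(f(0))\geq 0$ and the residue class of $f(0)$ lies in $\F_q$.
\end{lemma}

\begin{proof}
Write $f=\sum_i c_iT^i$. We may assume that $c_0\neq 0$. By (\ref{eq:Rm}) and (\ref{eq:min}), we have $v(c_0)\leq v(s^ic_i^q)$ for every $i$. For $i=0$ this gives $v(c_0)\geq 0$. For $i\geq 1$, a nonzero term $s^ic_i^q$ then has a valuation that is nonnegative and not divisible by $q$, hence positive. Reducing (\ref{eq:Rm}) gives $\overline{c}_0=\overline{c}_0^{\,q}$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $k$ has a discrete valuation whose residue field contains only finitely many elements algebraic over $\F_p$. For every $N\geq 1$ there are a smooth connected unipotent $k$-group $G$ of class $p$ and a $G$-torsor $X$ such that:
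\begin{enumerate}
\item $X$ has a point over a separable extension of prime degree $\ell\neq p$, and a point over a cyclic extension of $p$-power degree;
\item $X$ has no point over any extension of degree at most $N$ of $k$, or of its completion $\hat{k}$.
\end{enumerate}
\end{theorem}

The hypothesis holds for local fields of characteristic $p$. An infinite finitely generated field is a finite extension of some $\F_p(s_1,\dots,s_n)$ with $n\geq 1$, and any extension of the $s_1$-adic valuation has a finitely generated residue field. So Theorem \ref{thm:main} contains Theorem A.

\begin{proof}
Let $\kappa$ be the residue field and let $\F_r$ be the algebraic closure of $\F_p$ in $\kappa$. Choose $a\geq 1$ with $p^a>N$, put $r_0=r^{p^{a-1}}$, and let $\ell$ be a prime divisor of $1+r_0+\cdots+r_0^{p-1}$. This sum is congruent to $1$ modulo $p$ and to $p$ modulo $r_0-1$. Hence $\ell\neq p$ and $\ell\nmid r_0-1$. It follows that $r$ has order exactly $p^a$ modulo $\ell$. In particular $\ell>N$.

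Let $s\in k$ be a uniformizer, and choose $q=p^n$ with $p\nmid n$ and $q>pN$. Set
\[E=k(s^{1/\ell}),\qquad G=G(E,s,q),\qquad X=X(E,s,q).\]

The extension $E/k$ is separable of degree $\ell$, and $X(E)\neq\emptyset$ by Proposition \ref{prop:Epoint}. Let $k_1$ be the largest subextension of $p$-power degree in the cyclic extension $k(\mu_\ell)/k$. Then $E(\mu_\ell)/k_1$ is Galois of degree prime to $p$, so $X(k_1)\neq\emptyset$ by Proposition \ref{prop:galois}. This proves (1).

An extension of $k$ of degree at most $N$ embeds in such an extension of $\hat{k}$. For (2), it is therefore enough to consider $K/\hat{k}$ with $[K:\hat{k}]\leq N$. The field $K$ is complete for a discrete valuation $v_K$. We have $e:=v_K(s)\leq N$, and the residue field $\kappa_K$ has degree at most $N$ over $\kappa$. Irreducible polynomials over $\F_r$ stay irreducible over $\kappa$, so the algebraic closure of $\F_p$ in $\kappa_K$ is $\F_{r^h}$ for some $h\leq N$. Since $p^a\nmid h$, the order of $r^h$ modulo $\ell$ is $p^b$ for some $b\geq 1$. Thus $K(\mu_\ell)/K$ is unramified of degree $p^b$. Since $\ell\nmid e$, the field $L=K(\mu_\ell,s^{1/\ell})$ is totally ramified of degree $\ell$ over $K(\mu_\ell)$. So $\Gamma=\Gal(L/K)$ has order $\ell p^b$ and is transitive on the $\ell$th roots of $s$. This is \ref{item:o1}.

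Let $\mathcal{O}$ be the valuation ring of $L$ and let $\rho:\mathcal{O}\rightarrow\kappa_L$ be the residue map. We have $v_L(s)=e\ell$. For $1\leq j\leq p$ we have $0<je<q$, so $q\nmid je\ell$. By Lemma \ref{lem:valued}, every $f\in R_m(L)$ with $m\leq p$ has $f(0)\in\mathcal{O}$ and $\rho(f(0))\in\F_q$. The degree of $\rho(f(0))$ over $\kappa_K$ divides both $n$ and $[\kappa_L:\kappa_K]=p^b$. Hence $\rho(f(0))$ lies in $\kappa_K$ and is fixed by $\Gamma$. This is \ref{item:o2}, and Proposition \ref{prop:obstruction} shows that $X(K)=\emptyset$.

Lastly, the class of $G$ is at most $p$ by Lemma \ref{lem:group}, and it is at least $p$ by Proposition \ref{prop:class}.
\end{proof}

\begin{example}\label{exmp:two}
Let $k$ be $\F_2(s)$ or $\F_2((s))$ with the $s$-adic valuation, and let $N=1$. In the proof above we can take $\ell=3$ and $q=8$. Then $L/k$ has Galois group $S_3$ and $k_1=k(\mu_3)$. Write $I=\{0,1,2\}$, where $0$ is the inclusion of $E$ in $L$. The group $S_3$ is transitive on the letters and simply transitive on the six words of length two. By (\ref{eq:points}), a point $g$ is determined by
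\[a=g_0\in \Res_{E/k}(R_1)\quad\mbox{and}\quad b=g_{(1,2)}\in \Res_{L/k}(R_2).\]
The equation $t(g)=1$ becomes $\Tr_{E/k}(a)=1$. The three equations (\ref{eq:shuffle}) are conjugate, and the one for $S=\{1,2\}$ becomes $\Tr_{L/E}(b)=a'a''$. This is Example B, and (\ref{eq:product}) gives its dimension as $2+3\cdot 2=8$.
\end{example}

\begin{remark}
The same groups violate the norm principle. The map $t$ descends to a homomorphism from the smooth connected group $H=H(E,s,q)$ onto the commutative group $R_1$. The element $1$ lies in $t(H(E))$, and its trace to $k$ is $\ell\cdot 1$. If this trace were in the subgroup $t(H(k))$, then so would be $1$, because $R_1$ is killed by $p$. That would give a $k$-point of $X$.
\end{remark}

\subsection{Function fields}
Over a function field we can do without the residue map, because the groups $R_m$ have only constant points once $q$ is large.

\begin{lemma}\label{lem:function}
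Let $k_0$ be a field over which $s$ is transcendental, and let $L$ be an extension of $k_0(s)$ of finite degree $D$. If $q>pD+1$ and $m\leq p$, then every $f\in R_m(L)$ is a constant polynomial with value in $\F_q$.
\end{lemma}

\begin{proof}
Replacing $L$ by a compositum with $\overline{k}_0$ does not increase $D$, so we may assume that $k_0$ is algebraically closed. Let $v$ be a place of $L/k_0$. If $s$ is regular at $v$, let $\alpha\in k_0$ be its value there, and otherwise let $\alpha=0$. Then $z=s-\alpha$ satisfies $0<|v(z)|\leq D$, so (\ref{eq:min}) applies to $z$.

Take any $f\in L[T]$ of degree at most $p$, and expand it as $f=\sum_i b_i(T-\alpha^{1/q})^i$. Then $\Phi(f)=\sum_i z^ib_i^q$. By (\ref{eq:min}), the map $\Phi$ is injective on these polynomials. Since $f(0)$ is a $k_0$-linear combination of the $b_i$, we also get
\[v(\Phi(f))\leq pD+q\min_i v(b_i)\leq pD+q\,v(f(0)).\]

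Now let $f\in R_m(L)$ and put $c=f(0)=\Phi(f)$. If $c\neq 0$, then the inequality reads $(q-1)v(c)\geq -pD$, which forces $v(c)\geq 0$. As $v$ was arbitrary, $c$ has no poles and lies in $k_0$. Then $\Phi(f-c^{1/q})=0$, so $f$ is the constant $c^{1/q}$. Evaluating at $0$ gives $c=c^{1/q}$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $k$ be a function field. Let $E/k$ be a finite separable extension with Galois closure $L$. The following are equivalent:
\begin{enumerate}
\item the degree $[L:k]$ is prime to $p$;
\item every torsor under a smooth connected unipotent $k$-group that has an $E$-point also has a $k$-point.
\end{enumerate}
When (1) fails, there is a counterexample to (2) under a group of class at most $p$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:galois} shows that (1) implies (2). Suppose that $p$ divides $[L:k]$. Write $k$ as a finite extension of $k_0(s)$, for a subfield $k_0$ and an element $s$ transcendental over it. Choose $n$ prime to $[L:k]$ and so large that $q=p^n$ exceeds $p[L:k_0(s)]+1$. The torsor $X=X(E,s,q)$ has an $E$-point by Proposition \ref{prop:Epoint}.

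We apply Proposition \ref{prop:obstruction} with $K=k$. Condition \ref{item:o1} holds by assumption. By Lemma \ref{lem:function}, every $f\in R_m(L)$ with $m\leq p$ has $f(0)\in\F_q$. The degree of $f(0)$ over $k$ divides both $n$ and $[L:k]$, so $f(0)\in k$. Thus \ref{item:o2} holds with $\mathcal{O}=L$ and $\rho$ the identity, and $X(k)=\emptyset$.
\end{proof}

This reaches fields such as $\overline{\F}_p(s)$, to which Theorem \ref{thm:main} does not apply.

\begin{corollary}
Over every function field of characteristic $p$ there is a torsor under a smooth connected unipotent group which has a zero-cycle of degree one and no rational point.
\end{corollary}

\begin{proof}
Function fields are Hilbertian, and every symmetric group is a Galois group over a Hilbertian field \cite[Chapters 13 and 16]{FJ}. So there is a separable $E/k$ of degree $p+1$ whose Galois closure has group $S_{p+1}$. Apply Theorem \ref{thm:criterion} and Remark \ref{rmk:index}.
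\end{proof}

\subsection{The Hasse principle}
Theorem \ref{thm:criterion} leaves us free to choose $E$, and in particular to make all of the decomposition groups small.

\begin{theorem}\label{thm:hasse}
Let $k$ be a global function field of characteristic $p$. There are a prime $\ell\neq p$ and a torsor $X$ under a smooth connected unipotent $k$-group such that $X$ has points over separable extensions of degrees $\ell$ and $p$, and over every completion of $k$, while $X(k)=\emptyset$.
\end{theorem}

\begin{proof}
Let $\F_r$ be the field of constants of $k$. As in the proof of Theorem \ref{thm:main}, there is a prime $\ell\neq p$ modulo which $r$ has order $p$. Choose $u\in k$ such that $k/\F_r(u)$ is finite and separable. Choose distinct monic irreducible polynomials $P,Q\in\F_r[u]$, both unramified in $k$, whose degrees are equal and divisible by $p$. The zeros and poles of $h=P/Q$ on $k$ are simple, and their residue fields contain $\F_{r^p}=\F_r(\mu_\ell)$.

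The field $E=k(h^{1/\ell})$ has degree $\ell$ over $k$. Its Galois closure $L=E(\mu_\ell)$ has a nonabelian Galois group of order $\ell p$. By Theorem \ref{thm:criterion} there is a torsor $X$ with $X(E)\neq\emptyset$ and $X(k)=\emptyset$. Proposition \ref{prop:galois}, applied to $L/k(\mu_\ell)$, gives a point over the degree $p$ extension $k(\mu_\ell)$.

Let $v$ be a place of $k$, with decomposition group $D_v\subset\Gal(L/k)$. If $v$ is a zero or a pole of $h$, then $\mu_\ell\subset k_v$ and the order of $D_v$ divides $\ell$. At every other place $L/k$ is unramified, so $D_v$ is cyclic. Hence $D_v$ always has order $1$, $\ell$, or $p$. In the first two cases $X(k_v)\neq\emptyset$ by Proposition \ref{prop:galois}. In the last case $D_v$ fixes one of the $\ell$ roots of $T^\ell-h$, because $p\nmid\ell$. Then $E$ embeds in $k_v$, and again $X(k_v)\neq\emptyset$.
\end{proof}

\begin{remark}\label{rmk:BM}
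Locally constant Brauer classes do not explain this failure of the Hasse principle. Suppose that $\alpha\in\Br(X)$ comes from a class $\alpha_v\in\Br(k_v)$ at every place $v$. Evaluating $\alpha$ on a zero-cycle of degree one gives an element of $\Br(k)$ whose localizations are the $\alpha_v$. So the invariants of the $\alpha_v$ sum to zero, and $\alpha$ pairs trivially with every adelic point of $X$.
\end{remark}

\begin{thebibliography}{CGP15}

\bibitem[BL90]{BL}
E.~Bayer-Fluckiger and H.~W. Lenstra, Jr., \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. \textbf{112} (1990), 359--373.

\bibitem[Bha16]{Bhaskhar}
N.~Bhaskhar, \emph{On Serre's injectivity question and norm principle}, Comment. Math. Helv. \textbf{91} (2016), 145--161.

\bibitem[Bla11]{Black}
J.~Black, \emph{Zero cycles of degree one on principal homogeneous spaces}, J. Algebra \textbf{334} (2011), 232--246.

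\bibitem[CGP15]{CGP}
B.~Conrad, O.~Gabber, and G.~Prasad, \emph{Pseudo-reductive groups}, second ed., New Mathematical Monographs, vol.~26, Cambridge University Press, 2015.

\bibitem[FJ08]{FJ}
M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer, 2008.

\bibitem[Flo04]{Florence}
M.~Florence, \emph{Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. (2004), no.~54, 2897--2914.

\bibitem[GS18]{GSS}
R.~Gordon-Sarney and V.~Suresh, \emph{Totaro's question on zero cycles on torsors}, Duke Math. J. \textbf{167} (2018), 385--395.

\bibitem[Khu98]{Khukhro}
E.~I. Khukhro, \emph{$p$-automorphisms of finite $p$-groups}, London Mathematical Society Lecture Note Series, vol.~246, Cambridge University Press, 1998.

\bibitem[Laz54]{Lazard}
M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. (3) \textbf{71} (1954), 101--190.

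\bibitem[LS79]{LS}
G.~O. Losey and S.~E. Stonehewer, \emph{Local conjugacy in finite soluble groups}, Quart. J. Math. Oxford Ser. (2) \textbf{30} (1979), 183--190.

\bibitem[Mil54]{Milnor}
J.~Milnor, \emph{Link groups}, Ann. of Math. (2) \textbf{59} (1954), 177--195.

\bibitem[Oes84]{Oesterle}
J.~Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. \textbf{78} (1984), 13--88.

\bibitem[Par05]{Parimala}
R.~Parimala, \emph{Homogeneous varieties---zero-cycles of degree one versus rational points}, Asian J. Math. \textbf{9} (2005), 251--256.

\bibitem[Ros21]{Rosengarten}
Z.~Rosengarten, \emph{Pathological behavior of arithmetic invariants of unipotent groups}, Algebra Number Theory \textbf{15} (2021), 1593--1626.

\bibitem[Rus70]{Russell}
P.~Russell, \emph{Forms of the affine line and its additive group}, Pacific J. Math. \textbf{32} (1970), 527--539.

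\bibitem[San81]{Sansuc}
J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981), 12--80.

\bibitem[Ser62]{Serre62}
J.-P. Serre, \emph{Cohomologie galoisienne des groupes alg\'ebriques lin\'eaires}, Colloque sur la th\'eorie des groupes alg\'ebriques (Bruxelles, 1962), pp.~53--68.

\bibitem[Ser95]{Serre95}
J.-P. Serre, \emph{Cohomologie galoisienne: progr\`es et probl\`emes}, S\'eminaire Bourbaki, Exp.\ No.~783, Ast\'erisque \textbf{227} (1995), 229--257.

\bibitem[Tot04]{Totaro}
B.~Totaro, \emph{Splitting fields for $E_8$-torsors}, Duke Math. J. \textbf{121} (2004), 425--455.

\end{thebibliography}
\end{document}
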